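\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Gr}{\mathit{Gr}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ehr}{ehr}

\title{Ehrhart positivity and the positive Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A positroid is the matroid of a point in the positive Grassmannian. We prove that the Ehrhart polynomial of every positroid polytope has positive coefficients, as conjectured by Ferroni, Jochemko, and Schr\"oter. This follows from an analogue of Pick's formula for all lattice polypositroids: the number of lattice points is the sum of the volumes of the faces, each weighted by an explicit probability read off from a noncrossing partition. We also show that every Ehrhart coefficient is monotone under inclusion of polypositroids, and that the same weights give the Todd class of the associated toric variety. We close with consequences for basis shape loci and Wilson loop diagrams.
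\end{abstract}

\section{Introduction}

Place the elements of $[n]$ in order around a circle, and write $x(I) = \sum_{i \in I} x_i$ for $x \in \rr^n$ and $I \subseteq [n]$. A \textit{generalized permutohedron} is a polytope in $\rr^n$ each of whose edges is parallel to some $e_i - e_j$. It lies in a hyperplane on which $x([n])$ is constant.

\begin{definition}[Lam and Postnikov \cite{LP}]
A \textit{polypositroid} is a generalized permutohedron which is cut out of this hyperplane by inequalities $x(I) \leq b_I$, where the sets $I$ are cyclic intervals.
\end{definition}

The main examples are the matroid polytopes of positroids. A lattice polytope $P$ has an \textit{Ehrhart polynomial} $\ehr(P,t) = |tP \cap \zz^n|$, and $P$ is \textit{Ehrhart positive} if the coefficients of $t^0, \dots, t^{\dim P}$ are all positive.

Each face $F$ of a polypositroid determines a noncrossing partition $\pi_F$ of $[n]$, and the normal cone of $F$ determines a partial order on the blocks of $\pi_F$. The convex hulls of the blocks cut the disk into \textit{regions}. These notions are reviewed in Section \ref{sec:background}.

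\begin{definition} \label{def:weight}
For a region $R$ of $\pi_F$, let $m_R$ be the number of blocks bordering $R$, and let $\ell_R$ be the number of linear extensions of the order induced on these blocks. The \textit{weight} of $F$ is
\[
\alpha(F) = \prod_R \frac{\ell_R}{m_R!}.
\]
\end{definition}

Our main result, Theorem \ref{thm:main}, says that every lattice polypositroid satisfies
\begin{equation} \label{eqn:main}
\ehr(P,t) = \sum_{F} \alpha(F) \vol(F) \, t^{\dim F},
\end{equation}
where the sum is over the nonempty faces of $P$. The weights are positive, so all lattice polypositroids are Ehrhart positive.

\begin{example}
The uniform positroid $U_{2,4}$ has the octahedron as its polytope, and
\[
\ehr(P,t) = \tfrac{2}{3} t^3 + 2t^2 + \tfrac{7}{3} t + 1.
\]
The partition of an edge consists of a pair $\{i,j\}$ and two singletons, one above the pair and one below it. For eight edges, $i$ and $j$ are adjacent on the circle. All three blocks then border one region, and the weight is $1/6$. For the other four edges, the pair separates the singletons, and the weight is $1/4$. The edges therefore contribute $8/6 + 4/4 = 7/3$. The eight triangles have area $1/2$ and weight $1/2$, and the six vertices have weight $4/24$.
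\end{example}

Section \ref{sec:sums} shows that the right side of (\ref{eqn:main}) respects linear relations among indicator functions. Section \ref{sec:towers} evaluates it on a recursively built family of polytopes, where the key identity is the Leibniz rule for divided differences. Section \ref{sec:main} reduces the general case to this family. Theorem \ref{thm:monotone} then shows that an inclusion $P \subseteq P'$ of lattice polypositroids gives an inequality between each pair of corresponding Ehrhart coefficients. Section \ref{sec:comparison} compares (\ref{eqn:main}) with earlier results and derives a formula for the Todd class.

The question goes back to De Loera, Haws, and K\"oppe, who conjectured in \cite{DHK} that all matroid polytopes are Ehrhart positive. Ferroni and Schr\"oter found counterexamples in \cite{FS}. Ferroni, Jochemko, and Schr\"oter then proposed that the statement holds for positroids, as Conjecture 6.3 in \cite{FJS}. Our starting point is Marcott's work \cite{Mar}, which compares transversal matroids with positroids and identifies crossings as the obstruction to positivity. Li and Shao recently found a transversal matroid with a negative Ehrhart coefficient, and noted that the positroid conjecture remained unsettled \cite{LS}. Formula (\ref{eqn:main}) settles it, and shows that a negative coefficient also requires a crossing. Section \ref{sec:applications} records the consequences for the basis shape loci and Wilson loop cells of \cite{Mar}.

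\section{Background and notation} \label{sec:background}

\subsection{Generalized permutohedra}

Faces are nonempty, and a polytope is a face of itself. For $u \in \rr^n$, let $P^u$ be the face of $P$ on which $\langle u, x \rangle$ is maximal. The volume $\vol(F)$ is taken in the affine span of $F$, and is normalized so that the lattice of integer vectors parallel to $F$ has covolume one. A point has volume one. We write $\Delta_n$, or simply $\Delta$, for the convex hull of $e_1, \dots, e_n$. The following facts are standard; see \cite{Pos, PRW}.

\begin{theorem} \label{thm:facts}
Let $P$ be a generalized permutohedron, and let $b_I = \max_{x \in P} x(I)$.
\begin{itemize}
\item[(i)] The function $b$ is submodular. If $u_{i_1} > \dots > u_{i_n}$, then $P^u$ is the point with $x(I) = b_I$ for each $I = \{i_1, \dots, i_j\}$.
\item[(ii)] The face on which $x(I) = b_I$ is a product of generalized permutohedra in $\rr^I$ and $\rr^{[n] \setminus I}$.
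\item[(iii)] For each face $F$ there is a partition $\pi_F$ of $[n]$ such that the vectors parallel to $F$ are those with $x(B) = 0$ for all $B \in \pi_F$. There is a partial order $\prec$ on $\pi_F$ such that $P^u = F$ if and only if $u$ is constant on blocks and $u_B < u_C$ whenever $B \prec C$.
\item[(iv)] If $C$ covers $B$ in this order, then merging $B$ and $C$ gives the partition of a face containing $F$.
\end{itemize}
\end{theorem}

Write $\one_P$ for the indicator function of $P$. Linear relations among polytopes pass to faces:
\begin{equation} \label{eqn:faces}
\sum_i a_i \one_{P_i} = 0 \quad \Longrightarrow \quad \sum_i a_i \one_{P_i^u} = 0.
\end{equation}
Indeed, for $0 < \delta \ll \epsilon \ll 1$, the number $\one_P(x) - \one_{P^u}(x)$ is the Euler characteristic of $P \cap \{x' : \|x' - x\|_\infty \leq \epsilon, \ \langle u, x' - x \rangle \geq \delta\}$, which is linear in $\one_P$.

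\subsection{Noncrossing partitions}

The $n$ open arcs between consecutive points of the circle are \textit{gaps}. A partition of $[n]$ is \textit{noncrossing} if the convex hulls of its blocks are disjoint. Its \textit{regions} are the components of the complement of these hulls in the closed disk. Grouping the gaps by region gives the Kreweras complement \cite{Kre}. A region containing $m$ gaps borders $m$ blocks, and the bipartite graph recording which blocks border which regions is a tree. Two blocks bordering no common region are separated by a third, so merging them creates a crossing.

The \textit{outer region} is the one containing the gap between $n$ and $1$, and the other regions are \textit{inner}. The blocks bordering the outer region are \textit{outer blocks}. They are arranged from left to right in $[n]$.

\subsection{Positroids and polypositroids}

The positive Grassmannian $\Gr_{\geq 0}(k,n)$ consists of the row spaces of rank $k$ real $k \times n$ matrices whose maximal minors are nonnegative. A \textit{positroid} is the matroid of such a matrix. The \textit{matroid polytope} $P(\calB)$ of a matroid $\calB$ is the convex hull of the indicator vectors of its bases.

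\begin{theorem}[\cite{ARW, LP}] \label{thm:positroid}
A matroid $\calB$ on $[n]$ is a positroid if and only if $P(\calB)$ is a polypositroid.
\end{theorem}

The complement of a cyclic interval is a cyclic interval, so faces of polypositroids are polypositroids. The next two lemmas are essentially contained in \cite{ARW, LP}. We prove them in the form needed here.

\begin{lemma} \label{lem:noncrossing}
If $F$ is a face of a polypositroid, then $\pi_F$ is noncrossing. Two blocks forming a cover relation border a common region.
\end{lemma}

\begin{proof}
The affine span of $F$ is cut out by fixing $x(I)$ for certain cyclic intervals $I$. These intervals are unions of blocks, and their indicator vectors span the same space as those of the blocks. Any two blocks are therefore separated by a cyclic interval, and do not cross. The second claim follows by applying the first to the face in Theorem \ref{thm:facts}(iv).
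\end{proof}

Draw a nonempty proper cyclic interval $I$ as a directed chord $v \to w$, from the gap before $I$ to the gap after $I$. Two intervals \textit{cross} if their chords have four distinct endpoints and intersect. If $v \to w$ and $v' \to w'$ cross, their intersection and union are $v \to w'$ and $v' \to w$, in some order. For a vector $b$ indexed by the nonempty cyclic intervals, including $[n]$, put
\[
P_b = \{x \in \rr^n : x([n]) = b_{[n]}, \ x(I) \leq b_I \text{ for all } I\}.
\]
By Theorem \ref{thm:facts}(i), every polypositroid is $P_b$ for some $b$ satisfying
\begin{equation} \label{eqn:submodular}
b_I + b_J \geq b_{I \cap J} + b_{I \cup J} \quad \text{whenever $I$ and $J$ cross.}
\end{equation}

\begin{lemma} \label{lem:cone}
If $b$ satisfies (\ref{eqn:submodular}) and $P_b \neq \emptyset$, then $P_b$ is a polypositroid. It is a lattice polytope if $b$ is integral.
\end{lemma}

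\begin{proof}
Attach the partial sum $x_1 + \dots + x_i$ to the gap after $i$. Each inequality bounds the difference of the partial sums at the ends of its chord. Such systems are totally unimodular, which gives integrality.

The chords whose inequalities are tight along an edge of $P_b$ form a graph on the gaps with two components. If two tight intervals cross, then (\ref{eqn:submodular}) makes their intersection and union tight, so the two chords lie in the same component. The components are therefore complementary arcs of gaps, and the edge is parallel to some $e_i - e_j$.
\end{proof}

\section{Weighted face sums} \label{sec:sums}

For a polypositroid $P$, not necessarily a lattice polytope, define
\[
\Phi_d(P) = \sum_{\dim F = d} \alpha(F) \vol(F), \qquad \Phi(P) = \sum_d \Phi_d(P).
\]
We will read the weights as probabilities. Given a noncrossing partition, assign an independent uniform \textit{label} $\lambda(B,R) \in [0,1]$ to each pair consisting of a block $B$ and a region $R$ that it borders. A labeling of $\pi_F$ is \textit{compatible} with $F$ if $\lambda(B,R) < \lambda(C,R)$ whenever $B \prec C$ and both blocks border $R$. Then $\alpha(F)$ is the probability that the labeling is compatible.

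Section \ref{sec:monotone} needs a refinement of $\Phi$ for moving polytopes. Let $P \subset \rr^{n+1}$ be a polypositroid, and put
\[
P(s) = \{x \in \rr^n : (x,-s) \in P\}.
\]
Call $s$ \textit{regular} if no vertex of $P$ has last coordinate $-s$. For regular $s$, each face $F$ of $P(s)$ is a transverse slice of a face $\widetilde F$ of $P$. The block of $\pi_{\widetilde F}$ containing $n+1$ is $T \cup \{n+1\}$ for some $T \neq \emptyset$. Deleting $n+1$ gives $\pi_F$, and it follows that $P(s)$ is a polypositroid or is empty. The normal cone of $F$ is the projection of the normal cone of $\widetilde F$, so the two partial orders agree.

We call $T$ the \textit{moving block} of $F$, since it is the one block whose coordinate sum changes with $s$. It is an outer block, because $\pi_{\widetilde F}$ is noncrossing.

\begin{definition}
For $p \in [0,1]$, let $\alpha(F;p)$ be the probability that the labeling is compatible with $F$ and that the moving block has label at most $p$ in the outer region. For regular $s$, put
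\[
\Gamma_P(p,s) = \sum_{F \text{ a face of } P(s)} \alpha(F;p) \vol(F).
\]
\end{definition}

On each interval of regular values, $\Gamma_P$ is a polynomial in $p$ and $s$. It satisfies $\Gamma_P(0,s) = 0$ and $\Gamma_P(1,s) = \Phi(P(s))$.

\begin{lemma} \label{lem:valuation}
Suppose $\sum_i a_i \one_{P_i} = 0$ for polypositroids $P_i$. Then $\sum_i a_i \Phi(P_i) = 0$. Also, $\sum_i a_i \Gamma_{P_i}(p,s) = 0$ whenever $s$ is regular for every $P_i$.
\end{lemma}

\begin{proof}
Fix a noncrossing partition $\pi$ of $[n]$. Almost every labeling orders the blocks around each region. Since blocks and regions form a tree, these orders extend to a linear order on all the blocks. For each system of orders, fix a vector which is constant on blocks, has distinct values on distinct blocks, and induces the given orders. This defines a random vector $u_\pi$ which takes finitely many values and does not depend on any polytope.

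The partition of $P^{u_\pi}$ refines $\pi$, and equals $\pi$ exactly when this face has dimension $n - |\pi|$. If $\pi_F = \pi$, Lemma \ref{lem:noncrossing} shows that $P^{u_\pi} = F$ exactly when the labeling is compatible with $F$. So, writing $\vol_d$ for the volume in dimension $d$, which vanishes on faces of smaller dimension,
\begin{equation} \label{eqn:expectation}
\Phi_d(P) = \sum_{|\pi| = n-d} \mathbb{E} \left[ \vol_d(P^{u_\pi}) \right].
\end{equation}
The first claim follows from (\ref{eqn:faces}).

For the second, let $R_0$ be the outer region and let $T$ be an outer block of $\pi$. Extend $u_\pi$ to $u_{\pi,T} \in \rr^{n+1}$ by giving the last coordinate the value taken on $T$. The same reasoning gives
\[
\Gamma_P(p,s) = \sum_{\pi, T} \mathbb{E} \left[ \one_{\lambda(T,R_0) \leq p} \cdot \vol_{n - |\pi|} \big( P^{u_{\pi,T}}(s) \big) \right].
\]
Now apply (\ref{eqn:faces}) and restrict to the hyperplane $x_{n+1} = -s$.
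\end{proof}

\begin{lemma} \label{lem:product}
Let $P = P' \times P''$ be a polypositroid, where $P' \subset \rr^J$ for an interval $J$ not containing the last index. Then $P'$ and $P''$ are polypositroids in the induced cyclic orders, and
\[
\alpha(F' \times F'') = \alpha(F')\alpha(F''), \quad \Phi(P) = \Phi(P')\Phi(P''), \quad \Gamma_P = \Phi(P')\Gamma_{P''}.
\]
Every polypositroid in $\rr^n$ of dimension less than $n-1$ has such a factorization.
\end{lemma}

\begin{proof}
Each factor is obtained by fixing the coordinates of the other, and cyclic intervals restrict to cyclic intervals. So the factors are polypositroids.

The poset of $F' \times F''$ is the disjoint union of the two posets. Its regions are those of $F'$ and $F''$, except that the outer region of $F'$ merges with the region of $F''$ in which $J$ is inserted. A labeling is thus a pair of labelings, and compatibility is tested on each separately. In a slice of $P$, the moving block and its outer label come from the second factor. This proves the formulas.

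If $\dim P < n-1$, then $\pi_P$ has a block avoiding $n$. Choose such a block $J$ with $\max J - \min J$ minimal. It is an interval because $\pi_P$ is noncrossing, and Theorem \ref{thm:facts}(ii) gives the factorization.
\end{proof}

\section{Computations on towers} \label{sec:towers}

\begin{definition}
\textit{Towers} are the polytopes generated by the following rules.
\begin{itemize}
\item[(i)] A point of $\rr^1$ is a tower.
\item[(ii)] If $Q \subset \rr^n$ and $Q' \subset \rr^{n'}$ are towers, so is $Q \times Q' \subset \rr^{n+n'}$.
\item[(iii)] If $Q \subset \rr^n$ is a tower and $y \geq 0$, so is $Q_y = Q + y\Delta_n$.
\end{itemize}
A tower is \textit{integral} if it is built using only integer points and integers $y$.
\end{definition}

Towers are relatives of the polytopes of Pitman and Stanley \cite{PS}, and their lattice points can be counted by Postnikov's formula in \cite{Pos}. The task here is to compute their weighted face sums. Let $o(F)$ be the number of outer blocks of $\pi_F$, and put
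\[
G_Q(p) = \sum_F \alpha(F) \vol(F) \, p^{o(F)}.
\]
Then $G_Q(1) = \Phi(Q)$, and $G_{Q \times Q'} = G_Q G_{Q'}$ by Lemma \ref{lem:product}. Define a linear operator $D$ on the space $p\rr[p]$ of polynomials without constant term by
\[
D p^m = \sum_{j=1}^{m-1} \frac{p^{m-j}}{j}.
\]
Since $D$ lowers degrees, $e^{sD}f$ is a polynomial in $p$ and $s$. The goal of this section is the following theorem.

\begin{theorem} \label{thm:towers}
For every tower $Q$ and every $s \geq 0$, we have $G_{Q_s} = e^{sD} G_Q$. If $Q$ is integral, then $|Q \cap \zz^n| = \Phi(Q)$.
\end{theorem}

We first describe towers by inequalities. A family of sets is \textit{laminar} if any two members are nested or disjoint.

\begin{lemma} \label{lem:laminar}
The sets $Q + \rr^n_{\geq 0}$, with $Q$ a tower, are exactly the polyhedra defined by inequalities $x(J) \geq c_J$, where $J$ runs over a laminar family of intervals containing all singletons. Integers $c_J$ give integral towers. Every tower is a polypositroid.
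\end{lemma}

\begin{proof}
These polyhedra are generated from half-lines by taking products and imposing lower bounds on the sum of all coordinates. Products correspond to rule (ii). If $Q$ has coordinate sum $c$, then imposing $x([n]) \geq c+y$ on $Q + \rr^n_{\geq 0}$ gives $Q_y + \rr^n_{\geq 0}$ when $y \geq 0$, and changes nothing otherwise. This proves the first two claims.

It follows that $Q$ is cut out of the hyperplane $x([n]) = c$ by bounds on intervals. It is also a translate of a Minkowski sum of dilated coordinate simplices, so it is a generalized permutohedron.
\end{proof}

Write $f[p,q] = (f(p) - f(q))/(p-q)$, and write $f[p_0, \dots, p_k]$ for the higher divided differences of a polynomial $f$. For $f \in p\rr[p]$, put $f_s = e^{sD}f$ and $\widehat f(s) = f_s(1)$.

\begin{lemma} \label{lem:leibniz}
Let $f, g \in p\rr[p]$.
\begin{itemize}
\item[(i)] If $f = p^m$, then $\widehat f(s) = \binom{s+m-1}{m-1}$. For general $f$, we have $\sum_{s \geq 0} \widehat f(s) z^s = f\big(\frac{1}{1-z}\big)$.
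\item[(ii)] We have
\[
(fg)_s[p,q] = f_s[p,q] \, g(q) + f(p) \, g_s[p,q] + \int_0^s \!\! \int_0^1 f_\sigma[p,\xi] \, g_{s-\sigma}[\xi,q] \, d\xi \, d\sigma.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Lambda$ send $p^m$ to $p^{m-1}$ for $m > 1$, and send $p$ to $0$. Then $D = -\log(1-\Lambda)$, so $e^{sD} = (1-\Lambda)^{-s}$. For $f = p^m$, this gives $\widehat f(s) = \sum_{j=0}^{m-1} \binom{s+j-1}{j} = \binom{s+m-1}{m-1}$, which proves (i).

Checking on monomials, $Df$ differs from $\int_0^1 f[p,\xi] \, d\xi$ by a constant. Divided differences of positive order kill constants, so
\[
(D^k f)[p,q] = \int_{[0,1]^k} f[p, \xi_1, \dots, \xi_k, q] \, d\xi_1 \cdots d\xi_k.
\]
The Leibniz rule says that
\[
(fg)[p_0, \dots, p_{k+1}] = \sum_{i=0}^{k+1} f[p_0, \dots, p_i] \, g[p_i, \dots, p_{k+1}].
\]
Set $p_0 = p$ and $p_{k+1} = q$, and integrate over the other variables. This gives
\[
\begin{split}
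(D^k(fg))[p,q] = {} & (D^k f)[p,q] \, g(q) + f(p) \, (D^k g)[p,q] \\
& + \sum_{i+j = k-1} \int_0^1 (D^i f)[p,\xi] \, (D^j g)[\xi,q] \, d\xi.
\end{split}
\]
Multiply by $s^k/k!$ and sum over $k$. Since $\int_0^s \frac{\sigma^i}{i!} \frac{(s-\sigma)^j}{j!} \, d\sigma = \frac{s^{i+j+1}}{(i+j+1)!}$, we obtain (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:towers}]
The case $s = 0$ of the first claim is trivial, so let $s > 0$. The normal fan of $Q_s$ is the common refinement of those of $Q$ and $\Delta$, and does not depend on $s$. The poset of a face $F = (Q_s)^u$ has a greatest element $T$, namely the set of indices where $u$ is largest. We call $T$ the \textit{top} block. We prove two statements by induction on the construction of $Q$. The first is:
\begin{itemize}
\item[(a)] For each face $F$ of $Q_s$, the top block is outer. The outer blocks to its left are incomparable with the outer blocks to its right.
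\end{itemize}

Given (a), let $\kappa(F;p,q)$ be the probability of the following event. The labels in every inner region respect $\prec$. In the outer region, the labels of the blocks left of $T$ respect $\prec$ and are at most $p$, while those of the blocks right of $T$ respect $\prec$ and are at most $q$. Put
\[
K_Q(p,q;s) = \sum_{F \text{ a face of } Q_s} \kappa(F;p,q) \vol(F).
\]
The second statement is:
\begin{itemize}
\item[(b)] $K_Q(p,q;s) = (e^{sD} G_Q)[p,q]$.
\end{itemize}

The number $\alpha(F) p^{o(F)}$ is the probability that the labeling is compatible and all outer labels are at most $p$. Conditioning on the outer label of $T$, it equals $\int_0^p \kappa(F;\xi,\xi) \, d\xi$. Since $f[\xi,\xi] = f'(\xi)$, statements (a) and (b) for $Q$ imply
\begin{equation} \label{eqn:flow}
G_{Q_s}(p) = \int_0^p K_Q(\xi,\xi;s) \, d\xi = (e^{sD} G_Q)(p).
\end{equation}

For a point of $\rr^1$, we have $G_Q = p$ and $K_Q = 1$, so both statements hold. If they hold for $Q$, they hold for $Q_y$. Indeed, $(Q_y)_s = Q_{y+s}$, and $e^{(y+s)D}G_Q = e^{sD}G_{Q_y}$ by (\ref{eqn:flow}).

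Now suppose they hold for $Q$ and $Q'$. We have
\begin{equation} \label{eqn:cayley}
(Q \times Q')_s = \bigsqcup_{0 \leq \sigma \leq s} Q_\sigma \times Q'_{s-\sigma}.
\end{equation}
Sort the faces of this polytope according to the functionals $(u,u')$ which select them.

\textit{Case 1: $\max u > \max u'$.} These faces are the products $F \times F'$ of a face of $Q_s$ and a face of $Q'$. The poset is the disjoint union of the two posets, with the top block of $F$ placed above all other blocks. The outer blocks of $F'$ join the right outer blocks of $F$, so (a) holds. These faces contribute $K_Q(p,q;s) \, G_{Q'}(q)$ to $K_{Q \times Q'}$.

\textit{Case 2: $\max u < \max u'$.} Symmetrically, (a) holds and these faces contribute $G_Q(p) \, K_{Q'}(p,q;s)$.

\textit{Case 3: $\max u = \max u'$.} These faces correspond to pairs of cones, one from the normal fan of $Q_s$ and one from that of $Q'_s$. Writing $F_\sigma = (Q_\sigma)^u$ and $F'_\sigma = (Q'_\sigma)^{u'}$, the face is $\bigsqcup_\sigma F_\sigma \times F'_{s-\sigma}$. Its poset is obtained from the two posets by merging the top blocks $T$ and $T'$. The function $x(T)$ is a primitive lattice coordinate along the face, and it differs from $\sigma$ by a constant. So the volume of the face is
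\[
\int_0^s \vol(F_\sigma) \vol(F'_{s-\sigma}) \, d\sigma.
\]
The merged block is outer. The outer blocks on its left are those on the left of $T$ in $F_s$, and the outer blocks on its right are those on the right of $T'$ in $F'_s$. Thus (a) holds.

The merger creates one new inner region. This region borders $T \cup T'$, the right outer blocks of $F_s$, and the left outer blocks of $F'_s$. Conditioning on the label $\xi$ of $T \cup T'$ in the new region, the value of $\kappa$ on our face is
\[
\int_0^1 \kappa(F_s;p,\xi) \, \kappa(F'_s;\xi,q) \, d\xi.
\]

Adding the three cases,
\[
\begin{split}
K_{Q \times Q'}(p,q;s) = {} & K_Q(p,q;s) \, G_{Q'}(q) + G_Q(p) \, K_{Q'}(p,q;s) \\
& + \int_0^s \!\! \int_0^1 K_Q(p,\xi;\sigma) \, K_{Q'}(\xi,q;s-\sigma) \, d\xi \, d\sigma.
\end{split}
\]
Lemma \ref{lem:leibniz}(ii), with $f = G_Q$ and $g = G_{Q'}$, now gives (b) for $Q \times Q'$. This completes the induction and proves the first claim.

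For the second claim, we show by induction that an integral tower satisfies
\[
|Q_s \cap \zz^n| = \widehat{G_Q}(s) \quad \text{for all integers } s \geq 0.
\]
Both sides are $1$ for a point of $\rr^1$. Passing from $Q$ to $Q_y$ replaces $s$ by $s+y$ on both sides, by the first claim. Under products, the generating functions in $s$ of both sides are multiplicative, by (\ref{eqn:cayley}) and Lemma \ref{lem:leibniz}(i). Setting $s = 0$ finishes the proof.
\end{proof}

\section{Lattice points in polypositroids} \label{sec:main}

\begin{theorem} \label{thm:main}
If $P$ is a lattice polypositroid, then
\[
\ehr(P,t) = \sum_F \alpha(F) \vol(F) \, t^{\dim F}.
\]
In particular, $P$ is Ehrhart positive. This applies to the matroid polytope of every positroid.
\end{theorem}

The proof needs one more lemma. It plays the role that the Derksen--Fink decomposition into Schubert matroids \cite{DF} plays for arbitrary matroids, but all of its pieces are polypositroids. The involution used to prove it is modeled on Hatcher's surgery for arc complexes \cite{Hat}.

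\begin{lemma} \label{lem:span}
Let $P \subset \rr^n$ be a polypositroid, with $n \geq 2$. Then $\one_P$ is an integer combination of indicator functions of faces of towers of the form $(Q \times \{a\}) + y\Delta_n$, where $Q \subset \rr^{n-1}$ is a tower. If $P$ is a lattice polytope, the towers may be taken to be integral.
\end{lemma}

\begin{proof}
Write $P = P_b$ with $b_I = \max_P x(I)$, and work in the hyperplane $x([n]) = b_{[n]}$. We claim that
\begin{equation} \label{eqn:sieve}
\one_P = \sum_{\calL} (-1)^{|\calL|} \prod_{I \in \calL} \one_{x(I) > b_I},
\end{equation}
where $\calL$ runs over the families of pairwise noncrossing nonempty proper cyclic intervals. At a point of $P$, only the empty family contributes.

Fix $x \notin P$, put $\nu(I) = x(I) - b_I$, and call $I$ \textit{violated} if $\nu(I) > 0$. Choose an interval $I_0$ maximizing $\nu$, with chord $v \to w$. We give a sign-reversing involution on the noncrossing families $\calL$ of violated intervals. If no member of $\calL$ crosses $I_0$, add or remove $I_0$.

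Otherwise, consider the members of $\calL$ crossing $I_0$. An interval and its complement cannot both be violated, so these members meet the chord of $I_0$ at distinct points. Let $J$, with chord $v' \to w'$, be the one whose meeting point $o$ is nearest to $v$. Let $J'$ and $J''$ be the intervals $v \to w'$ and $v' \to w$. By (\ref{eqn:submodular}) and the choice of $I_0$,
\[
\nu(J') \geq \nu(J) + \nu(I_0) - \nu(J'') \geq \nu(J) > 0.
\]
A chord crossing $J'$ enters the triangle with vertices $v, w', o$. To leave the triangle, it must cross $J$, or else cross $I_0$ between $v$ and $o$. So no member of $\calL$ crosses $J'$, and we may add or remove $J'$. Since $J'$ does not cross $I_0$, doing so does not change $J$. This defines the involution and proves (\ref{eqn:sieve}).

Now rewrite each factor using the side of its chord which avoids $n$:
\[
\one_{x(I) > b_I} =
\begin{cases}
\one_{x(I) \geq b_I} - \one_{x(I) = b_I} & \text{if } n \notin I, \\
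1 - \one_{x([n] \setminus I) \geq b_{[n]} - b_I} & \text{if } n \in I.
\end{cases}
\]
For each $\calL$, these sides form a laminar family of intervals in $[n-1]$. Choose an integer $a$ such that all coordinates are at least $a$ on $P$. Multiply (\ref{eqn:sieve}) by $\prod_i \one_{x_i \geq a}$, which leaves the left side unchanged, and expand. Each term is defined by lower bounds on a laminar family of intervals, some of which must hold with equality. By Lemma \ref{lem:laminar}, the lower bounds alone define a polyhedron $(Q \times \{a\}) + \rr^n_{\geq 0}$. Its intersection with our hyperplane is empty or is a tower of the stated form. The equalities select a face or the empty set. If $P$ is a lattice polytope, all the constants are integers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We show that $|P \cap \zz^n| = \Phi(P)$ by induction on $n$. The case $n = 1$ is trivial. If $\dim P < n-1$, the claim follows from Lemma \ref{lem:product} and the inductive hypothesis. In particular, it holds for proper faces of integral towers. It holds for integral towers themselves by Theorem \ref{thm:towers}. By Lemma \ref{lem:valuation}, both sides respect linear relations among indicator functions, so Lemma \ref{lem:span} gives the claim for every $P$.

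Applying the claim to $tP$, whose faces have the same weights, gives the formula. Every weight is positive, and $P$ has faces of every dimension up to $\dim P$. The last sentence of the theorem follows from Theorem \ref{thm:positroid}.
\end{proof}

\begin{corollary}
Let $P_1, \dots, P_r$ be lattice polytopes whose Minkowski sum is a polypositroid. Then $|(t_1P_1 + \dots + t_rP_r) \cap \zz^n|$ is a polynomial in $t_1, \dots, t_r$ with nonnegative coefficients.
\end{corollary}

\begin{proof}
For positive $t_i$ these sums all have the same normal fan, so they are polypositroids with the same weights. The volume of each face is a polynomial in the $t_i$ whose coefficients are positive multiples of mixed volumes.
\end{proof}

\section{How do the coefficients vary?} \label{sec:monotone}

Enlarging a polytope can shrink or destroy some of its faces. So the following theorem is not a termwise consequence of (\ref{eqn:main}).

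\begin{theorem} \label{thm:monotone}
If $P \subseteq P'$ are polypositroids, then $\Phi_d(P) \leq \Phi_d(P')$ for all $d$. If both are lattice polytopes, then $\ehr(P',t) - \ehr(P,t)$ has nonnegative coefficients.
\end{theorem}

We will compute the derivative of $\Phi$ as one facet moves outward. The first step extends Theorem \ref{thm:towers} to the slices of any polypositroid.

\begin{proposition} \label{prop:flow}
For every polypositroid $P \subset \rr^{n+1}$ and every regular $s$,
\[
\frac{\partial}{\partial s} \Gamma_P(p,s) = D \, \Gamma_P(p,s).
\]
\end{proposition}

\begin{proof}
We induct on $n$. For $n = 0$, the regular slices are empty. If $\dim P < n$, use Lemma \ref{lem:product} and the inductive hypothesis.

Next, let $P = (Q \times \{a\}) + y\Delta_{n+1}$ for a tower $Q$. Its nonempty regular slices are $P(s) = Q_{s+a+y}$, with $0 < s+a+y < y$. The moving block of each face is its top block, so $\alpha(F;p) = \alpha(F)p^{o(F)}$. Theorem \ref{thm:towers} gives $\Gamma_P(p,s) = e^{(s+a+y)D}G_Q$, which satisfies the equation.

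For general $P$, Lemmas \ref{lem:span} and \ref{lem:valuation} now give the equation for all but finitely many $s$. Both sides are polynomial near any regular value, so it holds at all of them.
\end{proof}

\begin{lemma} \label{lem:derivative}
Let $f, g \in p\rr[p]$, and let $H$ be a polynomial with $H(s) - H(s-1) = \widehat f(s) \, \widehat g(-s)$. Then
\[
H'(0) = \int_0^1 \frac{(f(1) - f(p)) \, g(p)}{p(1-p)} \, dp.
\]
\end{lemma}

\begin{proof}
By bilinearity, we may take $g = p^m$ and $f(1) - f(p) = (1-p)p^j$, with $m \geq 1$ and $j \geq 0$. So $f = p$ if $j = 0$, and $f = p^{j+1} - p^j$ otherwise. The integral is $1/(j+m)$. Lemma \ref{lem:leibniz}(i) gives $\widehat f(-i) = (-1)^j \binom{i}{j}$. For positive integers $t$, we get
\[
\begin{split}
H(0) - H(-t) & = (-1)^j \sum_{i=0}^{t-1} \binom{i}{j} \binom{i+m-1}{m-1} \\
& = (-1)^j \binom{j+m-1}{j} \binom{t+m-1}{j+m}.
\end{split}
\]
The last binomial coefficient has derivative $(-1)^j j! \, (m-1)!/(j+m)!$ at $t = 0$. Thus $H'(0) = 1/(j+m)$.
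\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monotone}]
Let $\calC$ be the convex cone of vectors $b$ which satisfy (\ref{eqn:submodular}) and have $P_b \neq \emptyset$. The vector $b_I = |I|(n - |I|)$ lies in its interior. By Lemma \ref{lem:cone}, $P_b$ is a polypositroid for all $b \in \calC$. Its support function is continuous in $b$. So $\Phi_d(P_b)$ is continuous on $\calC$, by Theorem \ref{thm:facts}(i) and (\ref{eqn:expectation}).

Each minimal linear dependence among the functionals $x(I)$ gives a hyperplane, consisting of those $b$ which satisfy the same relation. These hyperplanes cut the interior of $\calC$ into open cones, which we call chambers. Fix a chamber $U$. For $b \in U$, exactly $n-1$ proper intervals are tight at each vertex of $P_b$. These sets of intervals do not depend on $b$, and the vertices are linear in $b$. So $\Phi(P_b)$ agrees on $U$ with a polynomial $N(b)$, whose homogeneous part of degree $d$ is $\Phi_d(P_b)$. We claim that for each proper cyclic interval $I$,
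\begin{equation} \label{eqn:partial}
\frac{\partial}{\partial b_I} \Phi_d(P_b) \geq 0 \quad \text{on } U.
\end{equation}

If the inequality for $I$ is nowhere tight, this derivative is zero. Otherwise, let $E_b$ be the facet on which $x(I) = b_I$, and let $\delta_I$ be the unit vector in the $b_I$ direction. If $b$ and $b - \delta_I$ are integer points of $U$, Theorem \ref{thm:main} gives
\begin{equation} \label{eqn:difference}
N(b) - N(b - \delta_I) = \Phi(E_b).
\end{equation}
Such points $b$ are Zariski dense, and both sides are polynomial on $U$. So (\ref{eqn:difference}) holds for all $b \in U$.

Fix $b \in U$, and choose $\epsilon > 0$ so that $b + s\delta_I \in U$ for $|s| \leq \epsilon$. Let $A$ and $A'$ be the images of $P_{b + \epsilon\delta_I}$ under the maps
\[
x \mapsto (x|_I, \ b_I - x(I)) \qquad \text{and} \qquad x \mapsto (x|_{[n] \setminus I}, \ x(I) - b_I),
\]
where each cyclic interval is read in order from its first element. Up to translation, each map replaces the coordinates in a cyclic interval by their sum. Such a map sends each $e_i - e_j$ to zero or to a vector of the same form. It also amounts to forgetting some partial sums, and eliminating variables from a system of bounds on differences leaves a system of the same kind. So $A$ and $A'$ are polypositroids.

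Every $s$ with $|s| < \epsilon$ is regular for $A$ and $A'$. Indeed, a vertex of $P_{b + \epsilon\delta_I}$ with $x(I) = b_I + s$ would be a vertex of $P_{b + s\delta_I}$ with $n$ tight intervals. For these $s$, Theorem \ref{thm:facts}(ii) gives
\[
E_{b + s\delta_I} = A(s) \times A'(-s).
\]
Put $f(p) = \Gamma_A(p,0)$ and $g(p) = \Gamma_{A'}(p,0)$. By Proposition \ref{prop:flow}, $\Phi(A(s)) = \widehat f(s)$ and $\Phi(A'(-s)) = \widehat g(-s)$. So (\ref{eqn:difference}) and Lemma \ref{lem:product} show that $H(s) = N(b + s\delta_I)$ satisfies the hypothesis of Lemma \ref{lem:derivative}. We conclude that
\[
\frac{\partial N}{\partial b_I}(b) = \sum_{F, F'} \vol(F) \vol(F') \int_0^1 \frac{\big(\alpha(F) - \alpha(F;p)\big) \, \alpha(F';p)}{p(1-p)} \, dp,
\]
where $F$ and $F'$ run over the faces of $A(0)$ and $A'(0)$. Both factors in the numerator are probabilities, so every term is nonnegative. Scaling $b$ leaves the integrals unchanged, so the part of degree $d-1$ is the sum of the terms with $\dim F + \dim F' = d-1$. This proves (\ref{eqn:partial}).

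Finally, write $P = P_b$ and $P' = P_{b'}$, where $b_I$ and $b'_I$ are the maxima of $x(I)$ on the two polytopes. Then $b, b' \in \calC$, $b \leq b'$, and $b_{[n]} = b'_{[n]}$. For a generic $\eta$ in the interior of $\calC$, the segment from $b + \eta$ to $b' + \eta$ lies in the chambers except at finitely many points. By (\ref{eqn:partial}) and continuity, $\Phi_d$ is nondecreasing along this segment. Letting $\eta \to 0$ gives the first statement, and Theorem \ref{thm:main} gives the second.
\end{proof}

\section{Comparison with earlier results} \label{sec:comparison}

Ehrhart positivity was known for hypersimplices \cite{Fer1}, minimal matroids \cite{Fer2}, rank two matroids \cite{FJS}, and panhandle matroids \cite{DMV}. Ferroni, Morales, and Panova proved it for snakes \cite{FMP1} and then for all lattice path matroids \cite{FMP2}. All of these are positroids in a suitable order, so Theorem \ref{thm:main} covers them by one argument. Neither half of the definition of a polypositroid suffices by itself. The counterexamples in \cite{FS, LS} are generalized permutohedra. The order polytopes in \cite{LT} have negative coefficients, and in difference coordinates they are defined by bounds on cyclic intervals.

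Definition \ref{def:weight} was suggested by \cite{FMP1}. There, the linear coefficient of the order polynomial of a fence with $a$ ascents and $b$ descents is shown to be $a! \, b!/(a+b+1)!$. This is our factor for a region in which one block lies above $a$ mutually incomparable blocks and below $b$ others.

Ferroni conjectured in \cite{Fer2} that the Ehrhart coefficients of a connected matroid lie between those of the minimal matroid and the uniform matroid of the same rank and size. The lower bound fails for general matroids by \cite{FS}, and we do not prove it for positroids. The upper bound for positroids is a special case of Theorem \ref{thm:monotone}.

\begin{corollary}
Among positroids of rank $k$ on $[n]$, the uniform matroid maximizes every Ehrhart coefficient.
\end{corollary}

McMullen showed in \cite{McM} that lattice points can always be counted by a sum of face volumes, with weights depending only on the normal cones. Such weights are not unique, and Berline and Vergne gave one construction in \cite{BV}. Castillo and Liu proposed proving Ehrhart positivity of generalized permutohedra through positivity of the Berline--Vergne weights \cite{CL1}. They later showed that the Todd class of the permutohedral variety is not effective in high dimensions \cite{CL2}. For polypositroids, our weights give an effective representative.

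\begin{corollary} \label{cor:todd}
Let $P \subset \rr^n$ be a lattice polypositroid of dimension $n-1$, let $X_P$ be its toric variety, and let $X_F$ be the orbit closure attached to a face $F$. In $A_*(X_P)_{\mathbb{Q}}$,
\[
\mathrm{Td}(X_P) = \sum_F \alpha(F) \, [X_F].
\]
\end{corollary}

\begin{proof}
We use the toric Riemann--Roch theory in Chapter 5 of \cite{Ful}. If $P$ is simple, then $X_P$ is smooth by total unimodularity. The polytope of any ample divisor is a lattice polypositroid with the same weights as $P$. By Theorem \ref{thm:main} and Riemann--Roch, the two sides therefore pair equally with all powers of ample divisors. These powers span the rational Chow ring, so Poincar\'e duality gives the equality.

In general, a small generic perturbation of $b$ inside $\calC$ gives a simple polypositroid whose normal fan refines that of $P = P_b$. The Todd class pushes forward under the resulting toric resolution. The class $[X_{F'}]$ maps to $[X_F]$ if the normal cone of $F'$ is a full-dimensional piece of the normal cone of $F$, and maps to zero if there is no such $F$. The weights of these pieces sum to $\alpha(F)$, since each weight is the probability that $u_{\pi_F}$ lies in the corresponding cone.
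\end{proof}

\section{Basis shape loci and Wilson loops} \label{sec:applications}

For $V \in \Gr(k,n)$, let $X_V$ be the closure of its orbit under the complex torus that rescales columns. By White's normality theorem \cite{Whi}, $X_V$ is the toric variety of the matroid polytope of $V$, and its Hilbert polynomial in the Pl\"ucker embedding is the Ehrhart polynomial of that polytope. So, for $V \in \Gr_{\geq 0}(k,n)$, this Hilbert polynomial has positive coefficients. None of them increases when $V$ degenerates to the boundary of its positroid cell.

Let $\calS = \{S_1, \dots, S_k\}$ be a family of subsets of $[n]$ which has a transversal. Its \textit{basis shape locus} $L(\calS)$ consists of the $k$-planes having a basis with supports $S_1, \dots, S_k$. A generic point of $L(\calS)$ represents the transversal matroid $\calB(\calS)$, by Proposition 3.1 in \cite{Mar}. Marcott calls $\calS$ \textit{noncrossing} if there are no cyclically ordered $a,b,c,d$ with $a,c \in S_i \setminus S_j$, $b \in S_j \setminus S_i$, and $d \in S_j$. Theorem 6.3 in \cite{Mar} says that $\calB(\calS)$ is a positroid whenever $\calS$ is a noncrossing minimal presentation. The same holds for the set system of an admissible Wilson loop diagram \cite{AM}.

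\begin{corollary}
Suppose $\calB(\calS)$ is a positroid, and let $V$ be a generic point of $L(\calS)$. Then the Hilbert polynomial of $X_V$ has positive coefficients. If shrinking the sets of $\calS$ gives a presentation of another rank $k$ positroid, no coefficient increases.
\end{corollary}

\begin{proof}
Shrinking the sets can only remove bases. Apply Theorems \ref{thm:main} and \ref{thm:monotone}.
\end{proof}

By the example of Li and Shao \cite{LS}, the positroid hypothesis cannot be dropped.

\begin{example}
The Wilson loop diagram $\{24, 46\}$ on six points has set system $\calS = \{2345, 4561\}$. Its matroid has rank two, with parallel pairs $23$ and $61$. Inclusion--exclusion gives the Ehrhart polynomial
\[
\binom{2t+5}{5} - 14\binom{t+4}{5} + 6\binom{t+3}{4},
\]
whose quadratic coefficient is $53/12$.

On the other side of (\ref{eqn:main}), the triangles have total weight $13/2$, and each has area $1/2$. There are also eleven unit squares. The square with blocks $23, 61, 4, 5$ has weight $4/24$. In each of the other ten, one parallel pair lies above a second pair, which lies above two singletons. Eight of these have weight $1/12$, and two have weight $1/6$. The total is $13/4 + 7/6 = 53/12$.
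\end{example}

\end{document}
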